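\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,fullpage,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bp}{\mathbf{P}}
\newcommand{\be}{\mathbf{E}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mc}{\mu^{\rm cont}}
\newcommand{\ct}{\mathcal{T}}

\begin{document}
\title{Continuous spectrum for random trees\\ and sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the limiting eigenvalue distribution of a uniform random tree is not purely atomic. Its continuous part charges every open interval and is the limiting distribution of the simple eigenvalues, so that a random tree on $n$ vertices has order $n$ distinct eigenvalues. A continuous part is present for every non-degenerate critical Galton--Watson tree with a $k\log k$ moment. We also prove that, for every $c>1$, the limiting eigenvalue distribution of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$ has an absolutely continuous part, whose density is positive almost everywhere on the real line. Both proofs decompose a tree along a spine into independent copies of itself. At criticality, we combine this with a bracketing argument modelled on that of Croydon and Hambly for stable trees. Above criticality, we combine it with Li's theorem on the Fourier decay of stationary measures.
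\end{abstract}

\section{Introduction}

The eigenvalue distributions of the adjacency matrices of large random trees and sparse random graphs have deterministic limits \cite{BES}, \cite{BL}, \cite{KSV}. Because small subtrees are repeated many times, these limits have atoms, and in the standard examples the atoms are dense in $\br$ \cite{BES}, \cite{Sal1}. Much less is known about the mass that the atoms leave over. This article answers two questions about it. The first is whether any mass is left over for the uniform random tree. The second is whether, for the Erd\H{o}s--R\'enyi graph, some of it is absolutely continuous as soon as there is a giant component.

We begin with the notation for the first question. Let $\xi$ be a probability distribution on $\{0,1,2,\dots\}$ such that
\begin{equation}\label{ass}
\sum_{k\geq1}k\xi(k)=1,\qquad \xi(1)<1,\qquad \sum_{k\geq1}k\log k\,\xi(k)<\infty .
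\end{equation}
Write $T$ for a Galton--Watson tree with offspring distribution $\xi$, and $T_n$ for $T$ conditioned to have $n$ vertices, where $n$ runs over the values for which this is possible. By the eigenvalues of a finite graph we mean those of its adjacency matrix. The empirical distribution of the eigenvalues of $T_n$ converges in probability to a deterministic probability measure $\mu$ (see \cite{BES}, or Proposition \ref{limit} below). We denote by $\mc$ the measure obtained from $\mu$ by removing its atoms.

\begin{thm}\label{critical}
Suppose that $\xi$ satisfies (\ref{ass}).\\
(a) The measure $\mc$ is non-zero. More precisely, for each $k\geq 1$ with $\xi(k)>0$, its support contains
\[\left\{\lambda\in\br:\ \sqrt{k}-1\leq|\lambda|\leq\sqrt{k}+1\right\}.\]
(b) If $\xi$ has finite variance, then, for every interval $I$, the number of simple eigenvalues of $T_n$ in $I$ and the number of distinct eigenvalues of $T_n$ in $I$, each divided by $n$, converge in probability to $\mc(I)$.
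\end{thm}

When $\xi$ is the Poisson distribution of mean one, $T_n$ has the shape of a uniformly chosen tree on $n$ labelled vertices, and the sets in part (a) cover $\br$. This gives the answer to the first question.

\begin{cor}\label{uniform}
The limiting eigenvalue distribution of the uniform random tree has a continuous part with support $\br$. There is a constant $\theta\in(0,1)$ such that, in probability, the uniform random tree on $n$ vertices has $(\theta+o(1))n$ distinct eigenvalues, all but $o(n)$ of which are simple.
\end{cor}

For the second question, let $\rho_c$ be the limit of the empirical eigenvalue distribution of $G(n,c/n)$, and let $D_c$ be the density of the absolutely continuous part of $\rho_c$.

\begin{thm}\label{super}
For every $c>1$, we have $D_c(\lambda)>0$ for Lebesgue almost every $\lambda\in\br$.
\end{thm}

\begin{rem}
The range of $c$ is optimal, since $\rho_c$ is purely atomic for $c\leq1$. The theorem concerns the eigenvalue distribution only, and makes no claim that eigenvectors are delocalised.
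\end{rem}

The closest earlier work is that of Bordenave, Sen and Vir\'ag \cite{BSV}, who proved that $\rho_c$ has a continuous part if and only if $c>1$. Their criterion for trees requires an invariant family of bi-infinite paths. The local limit of the uniform random tree has one end, and so contains no such path, and this case was left open. The difficulty is a real one: the canopy tree also has one end, and its spectral measure is purely atomic (see \cite{AW}, \cite{BSV}). For the uniform random tree, the atoms were studied by Bhamidi, Evans and Sen \cite{BES}, and by Salez \cite{Sal1}, \cite{Sal2}.

The methods of \cite{BSV} do not give absolute continuity. Arras and Bordenave \cite{AB} obtained an absolutely continuous part of $\rho_c$ for sufficiently large $c$, by proving the stronger statement that the Poisson Galton--Watson tree itself has absolutely continuous spectrum. That statement is expected to fail for $c$ close to $1$ (see \cite{BG}), and, for any $c$, at large $|\lambda|$. Theorem \ref{super} covers both of these regimes. To our knowledge, it was not previously known that $\rho_c$ has an absolutely continuous part for all $c>1$.

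Our starting point is the argument by which Croydon and Hambly \cite{CH} found the spectral asymptotics of stable trees. They remove a spine to leave independent copies of the tree, use bracketing to bound the effect of each cut on the eigenvalue counting function, and write this function as a sum of characteristics of subtrees. We apply the same three steps to discrete trees, and keep track of multiplicities. A subtree with $L$ suitable eigenvalues in an interval contributes at least $L-2$ eigenvalues to the whole tree. One of these can be absorbed by an atom only if it coincides with an eigenvalue of a tree hanging from the spine above. By independence, the expected number of coincidences can be bounded uniformly in $L$. Above criticality, the spinal decomposition shows that the Green's function, when it is real, is stationary for a random walk on ${\rm SL}_2(\br)$. A theorem of Li \cite{Li} then applies, and a vertex with many infinite branches produces a continuous density.

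Several other ideas are borrowed. Treating the eigenvalues of one region as fixed energies for an independent region is standard in multiscale analysis \cite{vDK}. The estimate in the appendix is a ping-pong argument for a spectral radius in the manner of Kesten \cite{Kes}, and a related contraction for Bernoulli potentials appears in \cite{SVW}. The connection between the tail of the Green's function and the spectral measure goes back to \cite{AAT} and \cite{Loo} (see also \cite{Pol}). Bourgain \cite{Bou} related the regularity of stationary measures to that of the density of states in one dimension.

Section \ref{prelim} collects the facts we need about Green's functions and describes the spinal decomposition. Parts (a) and (b) of Theorem \ref{critical} are proved in Sections \ref{contsec} and \ref{simplesec}, respectively. Section \ref{acsec} contains the proof of Theorem \ref{super} and a discussion of what remains open. The letter $C$ denotes finite constants whose value may change from line to line.

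\section{Green's functions and spinal decomposition}\label{prelim}

We first consider a deterministic finite rooted tree $t$, with $|t|$ vertices and adjacency matrix $A_t$. For a vertex $v$, let $t_v$ be the subtree formed by $v$ and its descendants. The subtrees at the children of the root are written $t_1,\dots,t_k$. Let $m_t(\lambda)$ be the multiplicity of $\lambda$ as an eigenvalue of $t$, and put $N_t(B):=\sum_{\lambda\in B}m_t(\lambda)$.

The Green's function $g_t(z)$ is the diagonal entry of $(z-A_t)^{-1}$ at the root. It is a rational function whose poles are simple and have positive residues. We write $\Pi(t)$ for the set of these poles, so that $\lambda\in\Pi(t)$ if and only if $t$ has a $\lambda$-eigenvector that does not vanish at the root. For a forest $\phi$, that is, a finite sequence of rooted trees, $|\phi|$ is the total number of vertices, $g_\phi$ is the sum of the Green's functions, and $\Pi(\phi)$ is the union of the sets of poles. The Schur complement formula reads
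\begin{equation}\label{schur}
g_t(z)=\frac{1}{z-\sum_{i}g_{t_i}(z)}.
\end{equation}
Set $K_t(\lambda):=\#\{i:\lambda\in\Pi(t_i)\}$. The following identities are of a classical type (cf.\ \cite{Sal2}).

\begin{lem}\label{mult}
For every $\lambda\in\br$,
\begin{equation}\label{onestep}
m_t(\lambda)-\sum_i m_{t_i}(\lambda)=\one_{\{\lambda\in\Pi(t)\}}-\one_{\{K_t(\lambda)\geq1\}},
\end{equation}
\begin{equation}\label{multsum}
m_t(\lambda)=\one_{\{\lambda\in\Pi(t)\}}+\sum_{v\in t}\left(K_{t_v}(\lambda)-1\right)_+ .
\end{equation}
\end{lem}
\begin{proof}
Since residues are positive, the poles of $\sum_ig_{t_i}$ are exactly the points at which $K_t\geq1$, and they are simple. By (\ref{schur}), these points are the zeros of $g_t$, which are therefore simple too. Cramer's rule gives $g_t(z)=\prod_i\det(z-A_{t_i})/\det(z-A_t)$, and comparing orders at $\lambda$ yields (\ref{onestep}). To obtain (\ref{multsum}), sum (\ref{onestep}) over all the subtrees $t_v$, and use that $\sum_v\one_{\{\lambda\in\Pi(t_v)\}}=\one_{\{\lambda\in\Pi(t)\}}+\sum_vK_{t_v}(\lambda)$.
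\end{proof}

The next lemma describes how an eigenvector passes along an edge.

\begin{lem}\label{edge}
Let $\psi$ be a $\lambda$-eigenvector of $t$, and let $v$ be a vertex with parent $v'$. If $\lambda\in\Pi(t_v)$, then $\psi(v')=0$. Otherwise, $\psi(v)=g_{t_v}(\lambda)\psi(v')$.
\end{lem}
\begin{proof}
The restriction $u$ of $\psi$ to $t_v$ solves $(\lambda-A_{t_v})u=\psi(v')\delta_v$. Let $P_E$ be the orthogonal projection onto $\ker(E-A_{t_v})$, so that $(\lambda-E)P_Eu=\psi(v')P_E\delta_v$. If $\lambda\in\Pi(t_v)$, then $P_\lambda\delta_v\neq0$, and the choice $E=\lambda$ gives $\psi(v')=0$. If not, then $P_\lambda\delta_v=0$, and
\[u(v)=\sum_{E\neq\lambda}\langle\delta_v,P_Eu\rangle=\psi(v')\sum_{E\neq\lambda}\frac{\|P_E\delta_v\|^2}{\lambda-E}=g_{t_v}(\lambda)\psi(v').\qedhere\]
\end{proof}

From here until the end of Section \ref{simplesec}, $\xi$ satisfies (\ref{ass}). This implies that $\xi(0)>0$, and that $\xi(k_0)>0$ for some $k_0\geq2$, which we fix.

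Suppose that $v$ is a vertex of depth at least $R$ in a rooted tree, and let $v=v_0,v_1,\dots,v_R$ be the path from $v$ towards the root. We call this path the spine above $v$. For $1\leq i\leq R$, let $F_i(v)$ be the forest of the subtrees at the children of $v_i$ other than $v_{i-1}$. To describe the limiting law of these forests, take $\hat\xi$ with $\bp(\hat\xi=k)=k\xi(k)$, and let $F$ consist of $\hat\xi-1$ independent copies of $T$. Let $F_1,F_2,\dots$ be copies of $F$, independent of each other and of $T$. The following decomposition is due to Aldous \cite{Ald} and, in this generality, Janson \cite{Jan1}.

\begin{propn}\label{spinal}
For each $R\geq0$, in probability as $n\to\infty$,
\[\sup_{\mathcal{A}}\left|\frac1n\#\left\{v\in T_n:\ ((T_n)_v,F_1(v),\dots,F_R(v))\in\mathcal{A}\right\}-\bp\left((T,F_1,\dots,F_R)\in\mathcal{A}\right)\right|\to0,\]
where only vertices of depth at least $R$ are counted.
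\end{propn}

Indeed, \cite{Jan1}, Theorem 7.12, states that $n^{-1}\#\{v:(T_n)_v=t\}\to\bp(T=t)$ in probability for each $t$. Prescribing $(T_n)_v$, the $R$ forests and the position of each spine vertex among its siblings amounts to prescribing $(T_n)_{v_R}$ with a marked vertex at depth $R$. The limiting frequencies of these marked trees sum to one, and so the convergence holds in total variation.

We will also need to control the size of $F$. Let $S_m$ be a sum of $m$ independent variables with law $\xi$. By the Otter--Dwass formula, $d$ independent copies of $T$ have total size $m\geq1$ with probability
\begin{equation}\label{otter}
\frac{d}{m}\bp(S_m=m-d)\leq Cdm^{-3/2}.
\end{equation}
Here we used the bound $\sup_x\bp(S_m=x)\leq Cm^{-1/2}$, which is valid for any non-degenerate $\xi$. In particular, $\be|T|^{1/4}<\infty$. Conditioning on $\hat\xi$ and applying Jensen's inequality, we deduce from (\ref{ass}) that
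\begin{equation}\label{logmoment}
\be\log(1+|F|)\leq4\be\log\left(1+|F|^{1/4}\right)\leq 4\be\log\left(1+\hat\xi\,\be|T|^{1/4}\right)<\infty.
\end{equation}

To finish the section, we identify $\mu$ and its atoms. As in \cite{CH}, the counting function is written as a sum of characteristics. Let $f$ be the generating function of $\xi$, and set $p_\lambda:=\bp(\lambda\in\Pi(T))$.

\begin{propn}\label{limit}
There is a probability measure $\mu$ such that $n^{-1}N_{T_n}(I)\to\mu(I)$ in probability, uniformly over all intervals $I$, including single points. Moreover,
\begin{equation}\label{atom}
\mu(\{\lambda\})=\be\left(K_T(\lambda)-1\right)_+=f(1-p_\lambda)+p_\lambda-1 .
\end{equation}
\end{propn}
\begin{proof}
Define $\eta_t(E):=N_t((-\infty,E])-\sum_iN_{t_i}((-\infty,E])$. By Cauchy interlacing, $\eta_t(E)\in\{0,1\}$, and clearly $N_t((-\infty,E])=\sum_v\eta_{t_v}(E)$. Proposition \ref{spinal} with $R=0$ therefore gives
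\[\sup_{E\in\br}\left|n^{-1}N_{T_n}((-\infty,E])-\be\eta_T(E)\right|\to0\]
in probability. A uniform limit of distribution functions is a distribution function, which proves the first claim. By (\ref{onestep}) and dominated convergence, the jump of $\be\eta_T$ at $\lambda$ is $p_\lambda-\bp(K_T(\lambda)\geq1)$. Since $\be K_T(\lambda)=p_\lambda$ and $\bp(K_T(\lambda)=0)=f(1-p_\lambda)$, this is (\ref{atom}).
\end{proof}

Note that if $\lambda$ is an atom of $\mu$, then $p_\lambda>0$, and hence $q_\lambda:=\bp(\lambda\in\Pi(F))>0$.

\section{Continuous spectrum at criticality}\label{contsec}

The main estimate of this section says that a single finite tree with sufficiently many poles in an interval forces $\mc$ to charge that interval.

\begin{propn}\label{key}
Let $I$ be a compact interval that contains none of the points $0,\pm\sqrt{k_0}$. There is a finite constant $C_I$ such that, for every finite rooted tree $t$,
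\[\mc(I)\geq\tfrac12\,\bp(T=t)\left(\#(\Pi(t)\cap I)-C_I\right).\]
\end{propn}

The proof uses three lemmas, the first of which is the bracketing step. Suppose that $\tau$ is a finite rooted tree, and that $v$ is a vertex of $\tau$ with parent $v'$. We say that \emph{$\lambda$ reaches $v$} if $\tau$ has a $\lambda$-eigenvector $\psi$ with $(\psi(v),\psi(v'))\neq(0,0)$.

\begin{lem}\label{bracket}
Let $V$ be a set of non-root vertices of $\tau$ such that $\tau_v=t$ for all $v\in V$, and let $V_\lambda$ be the set of those $v\in V$ that $\lambda$ reaches. For every interval $I$ and finite set $\Lambda\subseteq I$,
\[N_\tau(I\setminus\Lambda)\geq\left(\#(\Pi(t)\cap I)-2\right)\#V-\sum_{\lambda\in\Lambda}\#V_\lambda .\]
\end{lem}
\begin{proof}
The subtrees $\tau_v$, $v\in V$, have equal sizes, and so are disjoint. Deleting the edges to their parents leaves $\#V$ copies of $t$ and one further tree, $\tau'$ say. Each deletion changes the adjacency matrix by a matrix with one positive and one negative eigenvalue, and so changes the number of eigenvalues in any half-line by at most one. Hence
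\begin{equation}\label{b1}
N_\tau(I)\geq N_{\tau'}(I)+\left(N_t(I)-2\right)\#V.
\end{equation}

Now fix $\lambda$. By Lemma \ref{edge}, the map $\psi\mapsto(\psi(v),\psi(v'))$ has rank at most one on $\ker(\lambda-A_\tau)$, and it vanishes unless $\lambda$ reaches $v$. Thus the elements of this space with $\psi(v)=\psi(v')=0$ for all $v\in V$ form a subspace of codimension at most $\#V_\lambda$. Any such element restricts to an element of $\ker(\lambda-A_{\tau'})$ on $\tau'$. On each copy of $t$, it restricts to an element of $\ker(\lambda-A_t)$ that vanishes at the root. It follows that
\begin{equation}\label{b2}
m_\tau(\lambda)\leq m_{\tau'}(\lambda)+\left(m_t(\lambda)-\one_{\{\lambda\in\Pi(t)\}}\right)\#V+\#V_\lambda.
\end{equation}
Sum (\ref{b2}) over $\lambda\in\Lambda$ and subtract the result from (\ref{b1}). Since $N_{\tau'}(I\setminus\Lambda)\geq0$ and $N_t(I\setminus\Lambda)+\#(\Pi(t)\cap\Lambda)\geq\#(\Pi(t)\cap I)$, the lemma follows.
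\end{proof}

Next, we show that $\lambda$ can reach $v$ only through a coincidence of poles at the first spine vertex whose forest has a pole at $\lambda$.

\begin{lem}\label{barrier}
Let $v\in\tau$ have depth at least $j+1$, where $j\geq0$. Suppose that $\lambda\in\Pi(F_{j+1}(v))$, and that $\lambda\notin\Pi(F_i(v))$ for $1\leq i\leq j$. If $\lambda$ reaches $v$, then $\lambda\in\Pi(\tau_{v_j})$.
\end{lem}
\begin{proof}
Assume that $\lambda\notin\Pi(\tau_{v_j})$, and let $\psi$ be any $\lambda$-eigenvector of $\tau$. Applying Lemma \ref{edge} to a tree of $F_{j+1}(v)$ with a pole at $\lambda$ gives $\psi(v_{j+1})=0$. Applying it to $\tau_{v_j}$ then gives $\psi(v_j)=0$.

Suppose that $\psi(v_{i+1})=\psi(v_i)=0$ for some $1\leq i\leq j$. As $\lambda\notin\Pi(F_i(v))$, the same lemma shows that $\psi$ vanishes at the roots of the trees in $F_i(v)$. The eigenvalue equation at $v_i$ then forces $\psi(v_{i-1})=0$. By induction $\psi(v_1)=\psi(v_0)=0$, and so $\lambda$ does not reach $v$.
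\end{proof}

The third lemma shows that these coincidences are exponentially unlikely. Given $t$, set $T^{(0)}:=t$. For $j\geq1$, let $T^{(j)}$ be obtained by joining a new root to the roots of $T^{(j-1)}$ and of the trees in $F_j$. Define
\[E_j(\lambda):=\left\{\lambda\notin\Pi(F_i)\mbox{ for }1\leq i\leq j,\ \lambda\in\Pi(T^{(j)})\right\}.\]

\begin{lem}\label{anti}
For $I$ as in Proposition \ref{key}, there is a constant $\kappa\in(0,1)$ such that $\bp(E_j(\lambda))\leq\kappa^{j-1}$ for all $t$, all $\lambda\in I$ and all $j\geq0$.
\end{lem}
\begin{proof}
Set $x_j:=g_{T^{(j)}}(\lambda)\in\br\cup\{\infty\}$. Let $s_j:=g_{F_j}(\lambda)$ if $\lambda\notin\Pi(F_j)$, and let $s_j$ be a cemetery state $\dagger$ otherwise. By (\ref{schur}), $x_j=1/(\lambda-s_j-x_{j-1})$ whenever $s_j\neq\dagger$. Moreover, $E_j(\lambda)$ is the event that none of $s_1,\dots,s_j$ equals $\dagger$ and $x_j=\infty$.

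Let $\phi$ be the forest of $k_0-1$ single vertices. Let $\phi'$ be the forest in which one of these is replaced by a root with $k_0$ children, all of them leaves. Both are taken by $F$ with positive probability, neither has a pole in $I$, and
\[g_\phi(\lambda)-g_{\phi'}(\lambda)=\frac1\lambda-\frac{\lambda}{\lambda^2-k_0}=\frac{-k_0}{\lambda(\lambda^2-k_0)}\]
is bounded away from zero on $I$. The result is therefore a consequence of Lemma \ref{mobius} in the appendix.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We will take $C_I\geq2$, and so may assume that $L:=\#(\Pi(t)\cap I)\geq2$. Let $\kappa$ be as in Lemma \ref{anti}, and put $M_i:=M\kappa^{-i/2}$. By (\ref{logmoment}), we can choose $M$, independently of $t$, so that $\sum_{i\geq1}\bp(|F|>M_i)\leq1/2$.

Fix $R\geq1$ and a finite set $\Lambda\subseteq I$ of atoms of $\mu$. We apply Lemma \ref{bracket} to $\tau=T_n$, taking $V$ to be the set of vertices $v$ of depth at least $R$ such that $(T_n)_v=t$ and $|F_i(v)|\leq M_i$ for $1\leq i\leq R$. By Proposition \ref{spinal}, $\#V/n$ converges in probability to a limit that is at least $\bp(T=t)/2$.

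If $v\in V_\lambda$, then Lemma \ref{barrier} leaves two possibilities. Either $\lambda\notin\Pi(F_i(v))$ for all $i\leq R$, or there is a $j<R$ such that the forests above $v$ realise $E_j(\lambda)$, $\lambda\in\Pi(F_{j+1}(v))$ and $|F_{j+1}(v)|\leq M_{j+1}$. We apply Proposition \ref{spinal} to each of these conditions, noting that $F_{j+1}$ is independent of $E_j(\lambda)$. This shows that $n^{-1}\sum_{\lambda\in\Lambda}\#V_\lambda$ is bounded above by a random variable that converges in probability to
\[\bp(T=t)\sum_{\lambda\in\Lambda}\left((1-q_\lambda)^R+\sum_{j=0}^{R-1}\bp(E_j(\lambda))\,\bp\left(\lambda\in\Pi(F),\ |F|\leq M_{j+1}\right)\right).\]
A forest has at most as many poles as vertices, and so
\[\sum_{\lambda\in\Lambda}\bp\left(\lambda\in\Pi(F),\ |F|\leq M_{j+1}\right)\leq M_{j+1}.\]
By Lemma \ref{anti}, the double sum over $\lambda$ and $j$ is thus at most
\[C':=\sum_{j\geq0}\kappa^{j-1}M_{j+1}<\infty,\]
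which does not depend on $t$, $\Lambda$ or $R$. Letting $n\to\infty$ in Lemma \ref{bracket}, and using Proposition \ref{limit}, we obtain
\[\mu(I\setminus\Lambda)\geq\bp(T=t)\left(\frac{L-2}{2}-C'-\sum_{\lambda\in\Lambda}(1-q_\lambda)^R\right).\]
Each $q_\lambda$ is positive, and so the last sum tends to zero as $R\to\infty$. Finally, let $\Lambda$ increase to the set of all atoms in $I$. This gives the result with $C_I:=2+2C'$.
\end{proof}

It remains to exhibit trees with many poles.

\begin{proof}[Proof of Theorem \ref{critical}(a)]
Fix $k\geq1$ with $\xi(k)>0$. Let $I$ be a compact interval of positive length that is contained in $\{\sqrt k-1<|\lambda|<\sqrt k+1\}$ and avoids $0,\pm\sqrt{k_0}$. It is enough to prove that $\mc(I)>0$ for every such $I$.

Let $t^0$ be a single vertex, and let $t^{\ell+1}$ be obtained by joining a new root to the root of $t^\ell$ and to $k-1$ leaves. Each of these trees is taken by $T$ with positive probability. On $I$, the function $\lambda-(k-1)/\lambda$ is strictly increasing with values in $(-2,2)$. We can therefore write it as $2\cos\vartheta$, where $\vartheta=\vartheta(\lambda)\in(0,\pi)$ is continuous and strictly decreasing. By (\ref{schur}), $g_{t^\ell}=u_{\ell-1}/u_\ell$, where $u_{-1}=1$, $u_0=\lambda$ and $u_{\ell+1}=2\cos\vartheta\,u_\ell-u_{\ell-1}$. Explicitly,
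\[u_\ell(\lambda)=\frac{\lambda\sin((\ell+1)\vartheta)-\sin(\ell\vartheta)}{\sin\vartheta}.\]
Two consecutive terms of this sequence never vanish together, and so each zero of $u_\ell$ in $I$ is a pole of $g_{t^\ell}$. At a point where $\ell\vartheta=j\pi$ with $j$ an integer, we have $u_\ell=(-1)^j\lambda$. Hence there is a zero between any two consecutive points of this kind, and $\#(\Pi(t^\ell)\cap I)\to\infty$ as $\ell\to\infty$. Proposition \ref{key}, applied to $t^\ell$ with $\ell$ large, completes the proof.
\end{proof}

\section{Simple eigenvalues}\label{simplesec}

Throughout this section, $\xi$ has finite variance. Our aim is to show that almost all the repeated eigenvalues of $T_n$ are accounted for by finitely many atoms of $\mu$. For a finite set $\Lambda\subseteq\br$, let
\[W_n(\Lambda):=\sum_{\lambda\notin\Lambda}m_{T_n}(\lambda)\one_{\{m_{T_n}(\lambda)\geq2\}},\qquad a(\Lambda):=\sum_{\lambda\notin\Lambda}\mu(\{\lambda\}).\]

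\begin{propn}\label{repeat}
There is a constant $C$ such that, for every finite $\Lambda$ and every $\varepsilon\in(0,1/2)$,
\[\limsup_{n\to\infty}n^{-1}\be W_n(\Lambda)\leq C\left(\varepsilon^{-1/2}a(\Lambda)+\varepsilon^{1/2}\right).\]
\end{propn}

We introduce the characteristic $\Omega_\Lambda(t):=\sum_{\lambda\notin\Lambda}(K_t(\lambda)-1)_+$, and set $a_k:=\be(\Omega_\Lambda(T);|T|=k)$. Only countably many $\lambda$ are poles of finite trees, and so (\ref{atom}) gives $\sum_ka_k=a(\Lambda)$. We also need a bound on the individual terms.

\begin{lem}\label{toll}
There is a constant $C$, not depending on $\Lambda$, such that $a_k\leq C/k$ for all $k\geq4$.
\end{lem}
\begin{proof}
If $t_{i^*}$ is a largest subtree at the root of $t$, then
\[\Omega_\Lambda(t)\leq\sum_i\#\Pi(t_i)-\#\bigcup_i\Pi(t_i)\leq\sum_{i\neq i^*}|t_i|\leq\sum_i|t_i|\one_{\{|t_i|\leq|t|/2\}}.\]
Distinguishing one child of the root of $T$ gives the forest of its siblings the law of $F$. Therefore
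\[a_k\leq\sum_{j\leq k/2}j\,\bp(|T|=j)\,\bp(|F|=k-1-j).\]
Since $\be\hat\xi<\infty$, it follows from (\ref{otter}) that both $\bp(|T|=m)$ and $\bp(|F|=m)$ are at most $Cm^{-3/2}$ for $m\geq1$. Thus $a_k\leq Ck^{-3/2}\sum_{j\leq k/2}j^{-1/2}\leq C/k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{repeat}]
If $m\geq2$, then $m\leq2(m-1)$. Hence (\ref{multsum}) implies that $W_n(\Lambda)\leq2\sum_v\Omega_\Lambda((T_n)_v)$. The expectation of such a sum is given by the cycle lemma (see \cite{Jan2}, Section 5):
\[\be\sum_{v\in T_n}\Omega_\Lambda((T_n)_v)=n\sum_{k=1}^n\frac{\bp(S_{n-k}=n-k)}{\bp(S_n=n-1)}\,a_k .\]
By the local limit theorem, the ratio here is at most $C(n/(n-k+1))^{1/2}$. The terms of the sum with $k\leq(1-\varepsilon)n$ therefore total at most $C\varepsilon^{-1/2}a(\Lambda)$. By Lemma \ref{toll}, for large $n$ the remaining terms total at most
\[Cn^{-1/2}\sum_{1\leq i\leq\varepsilon n+1}i^{-1/2}\leq C\left(\varepsilon+n^{-1}\right)^{1/2}.\qedhere\]
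\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}(b)]
For every finite $\Lambda$, both the number of simple eigenvalues in $I$ and the number of distinct eigenvalues in $I$ lie between
\[N_{T_n}(I\setminus\Lambda)-W_n(\Lambda)\qquad\mbox{and}\qquad N_{T_n}(I\setminus\Lambda)+\#\Lambda.\]
By Proposition \ref{limit}, $n^{-1}N_{T_n}(I\setminus\Lambda)\to\mu(I\setminus\Lambda)$ in probability. As $\Lambda$ increases to the set of atoms of $\mu$, we have $\mu(I\setminus\Lambda)\to\mc(I)$ and $a(\Lambda)\to0$. Proposition \ref{repeat} with $\varepsilon$ small, together with Markov's inequality, now gives the result.
\end{proof}

Corollary \ref{uniform} follows, with
\[\theta=\mc(\br)=1-\sum_\lambda\left(e^{-p_\lambda}+p_\lambda-1\right).\]
This constant is positive by Theorem \ref{critical}(a), and is less than one because $p_0>0$.

\section{Absolutely continuous spectrum above criticality}\label{acsec}

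We now fix $c>1$, and let $\ct$ be a Galton--Watson tree with Poisson offspring distribution of mean $c$. We use the following standard facts (see \cite{BL}, \cite{BLS}). The adjacency operator of $\ct$ is almost surely essentially self-adjoint. If $\sigma_\ct$ is its spectral measure at the root, then $\rho_c=\be\sigma_\ct$. Finally, the Green's function $G_\ct(z):=\int(z-x)^{-1}\sigma_\ct(dx)$ satisfies
\begin{equation}\label{rde}
G_\ct(z)\Big(z-\sum_iG_{\ct_i}(z)\Big)=1,\qquad {\rm Im}\,z>0,
\end{equation}
where the $\ct_i$ are the subtrees at the children of the root.

By the theorems of Fatou and Fubini, for almost every $\lambda\in\br$ the boundary value $G(\lambda):=\lim_{\varepsilon\downarrow0}G_\ct(\lambda+i\varepsilon)$ exists and is finite almost surely. For such $\lambda$, the boundary values also satisfy (\ref{rde}). Define
\[\ell(\lambda):=\liminf_{y\to\infty}y\,\bp\left(|G(\lambda)|>y\right),\]
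where $y$ runs over the integers. The main step towards Theorem \ref{super} is the following.

\begin{propn}\label{tail}
Suppose that $\lambda\neq0$, that $G(\lambda)$ exists and is real almost surely, and that $\be|G(\lambda)|^{1/2}<\infty$. Then $\ell(\lambda)>0$.
\end{propn}

Before proving this, we explain its relevance to $D_c$. Recall the weak-type inequality for Cauchy transforms (see \cite{Loo}, \cite{Pol}): there is an absolute constant $C_0$ such that, for any finite positive measure $\sigma$ on $\br$ and any $y>0$,
\begin{equation}\label{weak}
\left|\left\{\lambda:\ \left|\lim_{\varepsilon\downarrow0}\int\frac{\sigma(dx)}{\lambda+i\varepsilon-x}\right|>y\right\}\right|\leq\frac{C_0\,\sigma(\br)}{y}.
\end{equation}

\begin{lem}\label{density}
For almost every $\lambda$, we have $\be|G(\lambda)|^{1/2}<\infty$ and
\[D_c(\lambda)\geq\max\left\{\frac1\pi\be|{\rm Im}\,G(\lambda)|,\ \frac{\ell(\lambda)}{4C_0}\right\}.\]
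\end{lem}
\begin{proof}
By (\ref{weak}), the integral of $|G|^{1/2}$ over a bounded interval is bounded by a deterministic constant, which gives the first claim. The absolutely continuous part of $\sigma_\ct$ has density $\pi^{-1}|{\rm Im}\,G|$, and taking expectations gives the first lower bound.

For the second, let $J:=[\lambda_0-2r,\lambda_0+2r]$ and $J':=[\lambda_0-r,\lambda_0+r]$. On $J'$, the restriction of $\sigma_\ct$ to the complement of $J$ contributes at most $1/r$ to $|G|$. Applying (\ref{weak}) to the restriction of $\sigma_\ct$ to $J$, we find that, for $y>2/r$,
\[y\left|\left\{\lambda\in J':|G(\lambda)|>y\right\}\right|\leq2C_0\,\sigma_\ct(J).\]
Take expectations and apply Fatou's lemma to obtain $\int_{J'}\ell(\lambda)d\lambda\leq2C_0\rho_c(J)$. Dividing by $2r$ and letting $r\to0$, Lebesgue's differentiation theorem shows that $\ell(\lambda_0)\leq4C_0D_c(\lambda_0)$ for almost every $\lambda_0$.
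\end{proof}

The proof of Proposition \ref{tail} rests on the following special case of \cite{Li}, Theorem 1.1. We let ${\rm SL}_2(\br)$ act on the projective line $\br\cup\{\infty\}$ by M\"obius maps.

\begin{thm}[Li]\label{li}
Let $\mathsf{M}$ be a random element of ${\rm SL}_2(\br)$ such that $\be\|\mathsf{M}\|^a<\infty$ for some $a>0$, and such that the support of its law generates a Zariski dense subgroup. Let $\nu$ be the stationary probability measure on the projective line. There is an $\varepsilon>0$ such that, whenever $r$ and $\varphi$ are smooth real functions on the projective line and $\varphi'$ does not vanish on the support of $r$,
\[\int e^{i\omega\varphi(x)}r(x)\nu(dx)=O\left(|\omega|^{-\varepsilon}\right),\qquad|\omega|\to\infty.\]
\end{thm}

For the next lemma and the proof that follows it, we fix $\lambda$ as in Proposition \ref{tail}, and let $\nu$ be the law of $G(\lambda)$ given that $\ct$ is infinite. We will use the fact that, given the number of children of the root and which of them have infinite subtrees, the subtrees $\ct_i$ are independent, and the infinite ones have the law of $\ct$ conditioned to be infinite.

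\begin{lem}\label{smooth}
There are an integer $K\geq1$ and a continuous, bounded, non-negative function $h\not\equiv0$ on $\br$ such that $\nu^{*K}(dx)\geq h(x)dx$.
\end{lem}
\begin{proof}
Condition on $\ct$ being infinite, and take as the first step of a spine the first child of the root whose subtree is infinite. Let $X$ be the value at $\lambda$ of the Green's function of this subtree, and let $s$ be the sum of the corresponding values for the other children. Then $X$ has law $\nu$ and is independent of $s$. By (\ref{rde}),
\[G(\lambda)=\frac1{\lambda-s-X}=\mathsf{M}_sX,\qquad\mathsf{M}_s:=\begin{pmatrix}0&1\\-1&\lambda-s\end{pmatrix}\in{\rm SL}_2(\br).\]
Thus $\nu$ is stationary for the law of $\mathsf{M}_s$.

We check the hypotheses of Theorem \ref{li}. Subadditivity of the square root gives
\[\be\left(|s|^{1/2}\;\middle|\;|\ct|=\infty\right)\leq\frac{c\,\be|G(\lambda)|^{1/2}}{\bp(|\ct|=\infty)}<\infty,\]
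which verifies the moment condition. With positive probability the spine vertex has no siblings, in which case $s=0$. With positive probability its only sibling is a leaf, in which case $s=1/\lambda$. The element $\mathsf{M}_0^{-1}\mathsf{M}_{1/\lambda}$ acts as translation by $1/\lambda$, and its conjugate by $\mathsf{M}_0$ is a non-trivial unipotent element fixing $0$. The Zariski closure of the group generated by the support therefore contains both the upper and the lower triangular unipotent subgroups. These generate ${\rm SL}_2(\br)$.

The measure $\nu$ is carried by $\br$. We can thus choose a smooth function $r:\br\to[0,1]$ with compact support and $\int r\,d\nu>0$, and a smooth function $\varphi$ on the projective line with $\varphi(x)=x$ near the support of $r$. By Theorem \ref{li}, the Fourier transform of the measure $r\nu$ is $O(|\omega|^{-\varepsilon})$. If $K\varepsilon>1$, then $(r\nu)^{*K}$ has an integrable Fourier transform, and hence a bounded continuous density $h$. Since $0\neq r\nu\leq\nu$, this function has the required properties.
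\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
Let $U$ be a non-empty open interval on which $h>0$, and choose an integer $m\geq1$ with $m|U|>1/|\lambda|$. Then $\nu^{*mK}$ dominates the measure with density $h^{*m}$. This density is continuous, and is positive on the interval $mU$.

We use finite subtrees to move $\lambda$ into this interval. Fix an integer $k>\lambda^2$. At $\lambda$, the Green's function of a leaf is $1/\lambda$, and that of a star consisting of a root and $k$ leaves is $\lambda/(\lambda^2-k)$. These two numbers have opposite signs. Consequently the sums
\[w_{a,b}:=\frac a\lambda+\frac{b\lambda}{\lambda^2-k},\qquad a,b\in\{0,1,2,\dots\},\]
meet every open interval of length greater than $1/|\lambda|$. Choose $a$ and $b$ so that $x_0:=\lambda-w_{a,b}\in mU$.

With some probability $p>0$, the subtrees at the children of the root of $\ct$ consist of exactly $a$ leaves, $b$ such stars and $mK$ infinite trees. Given this event, (\ref{rde}) shows that $1/G(\lambda)=x_0-Y$, where $Y$ has law $\nu^{*mK}$. Hence
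\[y\,\bp\left(|G(\lambda)|>y\right)\geq py\int_{x_0-1/y}^{x_0+1/y}h^{*m}(x)dx,\]
and the right-hand side converges to $2p\,h^{*m}(x_0)>0$ as $y\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
Let $\lambda\neq0$ be such that $G(\lambda)$ exists and is finite almost surely, and such that the conclusions of Lemma \ref{density} hold. Almost every $\lambda$ has these properties. If $G(\lambda)$ is non-real with positive probability, then $D_c(\lambda)\geq\pi^{-1}\be|{\rm Im}\,G(\lambda)|>0$. Otherwise Proposition \ref{tail} applies, and $D_c(\lambda)\geq\ell(\lambda)/4C_0>0$.
\end{proof}

Our arguments stop short of a full Lebesgue decomposition in either setting. Above criticality we discard a null set of energies, and so cannot exclude a singular continuous part. At criticality the local limit has only one infinite branch, and there is nothing with which to convolve $\nu$. We therefore do not know whether any of $\mc$ is absolutely continuous. However, the number of vertices at distance $r$ from a typical vertex grows with $r$, which suggests that an eigenvalue is subject to many small, nearly independent perturbations on every scale. On this heuristic basis only, we propose the following.

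\begin{conj}
Neither the limiting eigenvalue distribution of the uniform random tree, nor $\rho_c$ for any $c>1$, has a singular continuous part.
\end{conj}

\appendix

\section{Appendix}

We prove here the estimate on random M\"obius maps that was needed for Lemma \ref{anti}. Arithmetic takes place in $\br\cup\{\infty\}$, with $1/0=\infty$, $1/\infty=0$ and $\infty+a=\infty$ for $a\in\br$.

\begin{lem}\label{mobius}
For all $M,\delta>0$, there is a $\kappa\in(0,1)$ with the following property. Let $s,s_1,s_2,\dots$ be independent and identically distributed, taking countably many values in $\br\cup\{\dagger\}$. Suppose that there are real numbers $a,b$ with
\[|a-b|\geq\delta,\qquad\bp(s=a)\geq\delta,\qquad\bp(s=b)\geq\delta.\]
Let $|\lambda|\leq M$ and $x_0\in\br\cup\{\infty\}$, and set $x_j:=1/(\lambda-s_j-x_{j-1})$ until the first occurrence of $\dagger$. Then, for all $j\geq0$,
\[\bp\left(s_1,\dots,s_j\neq\dagger,\ x_j=\infty\right)\leq\kappa^{j-1}.\]
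\end{lem}
\begin{proof}
We work in $\ell^2(\br\cup\{\infty\})$, with respect to counting measure. Define
\[(\mathsf{T}_yu)(x):=u(x+y),\qquad(\mathsf{J}u)(x):=u\left(\frac1{\lambda-x}\right),\qquad\mathsf{S}:=\sum_{y\in\br}\bp(s=y)\mathsf{T}_y.\]
The operators $\mathsf{T}_y$ and $\mathsf{J}$ are unitary, and $\mathsf{S}$ is a contraction that commutes with each $\mathsf{T}_y$. The probability to be estimated equals $((\mathsf{SJ})^j\one_{\{\infty\}})(x_0)$, which is at most $\|\mathsf{SJS}\|^{\lfloor j/2\rfloor}$. It therefore suffices to bound $\|\mathsf{SJS}\|$ by a constant $\kappa^2<1$ that depends only on $M$ and $\delta$.

Write $\mathsf{T}:=\mathsf{T}_{a-b}$ and $d(u):=\|u-\mathsf{T}u\|$. If $\|u\|=1$, then $\|u+\mathsf{T}u\|=(4-d(u)^2)^{1/2}\leq2-d(u)^2/4$, and so
\begin{equation}\label{a1}
\max\{\|\mathsf{S}u\|,\|\mathsf{S}^*u\|\}\leq1-2\delta+\delta\|u+\mathsf{T}u\|\leq1-\delta d(u)^2/4.
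\end{equation}
Let $B:=[-M-1,M+1]$, and fix an integer $m$ with $m\delta>2M+2$. The sets $B+im(a-b)$, $0\leq i<25$, are disjoint. Hence, for any $u$, there is an $i<25$ such that $\|\one_B\mathsf{T}^{im}u\|\leq\|u\|/5$. It follows that
\begin{equation}\label{a2}
\|\one_Bu\|\leq\|u\|/5+25m\,d(u).
\end{equation}
Moreover, if $x\notin B$, then $1/(\lambda-x)\in B$. Thus, for any $u$ and $w$,
\begin{equation}\label{a3}
|\langle w,\mathsf{J}u\rangle|\leq\|\one_Bw\|\,\|u\|+\|w\|\,\|\one_Bu\|.
\end{equation}

Now let $u,w$ be unit vectors, and set $\varepsilon:=1/(125m)$. If $d(u)>\varepsilon$ or $d(w)>\varepsilon$, then (\ref{a1}) gives $|\langle\mathsf{S}^*w,\mathsf{JS}u\rangle|\leq1-\delta\varepsilon^2/4$. Otherwise, $d(\mathsf{S}u)$ and $d(\mathsf{S}^*w)$ are both at most $\varepsilon$. In this case (\ref{a2}) shows that $\|\one_B\mathsf{S}u\|$ and $\|\one_B\mathsf{S}^*w\|$ are at most $2/5$, and (\ref{a3}) gives $|\langle\mathsf{S}^*w,\mathsf{JS}u\rangle|\leq4/5$. We conclude that $\|\mathsf{SJS}\|\leq\max\{4/5,1-\delta\varepsilon^2/4\}<1$.
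\end{proof}

\end{document}
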